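\documentclass[a4paper,leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
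\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\Cstar}{\ensuremath{\mathrm{C}^*}}
\newcommand{\Ell}{\mathrm{Ell_{unord}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\vphi}{\varphi}
\newcommand{\sh}{\mathbin{\#}}

\title{Free absorption and the isomorphism problem for\\ right-angled Hecke C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}.
We prove that a reduced free product of two non-trivial tracial \Cstar-algebras freely absorbs an infinite semicircular system if and only if it is simple. The same holds for non-elementary amalgams over finite dimensional subalgebras. We deduce that simple amalgams of finite dimensional \Cstar-algebras are classified by K-theory and the trace pairing. This covers the reduced \Cstar-algebras of finitely generated icc virtually free groups and all simple right-angled Hecke \Cstar-algebras of virtually free type. Finally, we determine exactly when two single parameter Hecke \Cstar-algebras of $(\ZZ/2\ZZ)^{*n}$ are isomorphic, which solves a problem studied by Raum and Skalski.

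\section{Introduction}
\label{sec:introduction}

The Hecke \Cstar-algebras $\Cstar_{\mathbf q}(W)$ of a Coxeter group $W$ deform its reduced group \Cstar-algebra, and a basic question is how much of $W$ and of the parameter $\mathbf q$ they remember. Ever since Pimsner and Voiculescu distinguished the reduced \Cstar-algebras of free groups \cite{PV}, K-theory has been the first tool to try on such a question. Raum and Skalski \cite{RS} computed it for all right-angled Hecke \Cstar-algebras. For $W=(\ZZ/2\ZZ)^{*n}$ they determined which parameters are separated by the unordered Elliott invariant $\Ell$, consisting of the K-groups, the class of the unit, the tracial states and their pairing with $\rK_0$. Many parameters are not separated, and neither are some Coxeter groups. Raum and Skalski expected distinct parameters to give non-isomorphic algebras nevertheless, and pointed out that an isomorphism would force all free group factors to be isomorphic.

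The free group factors have since been shown to be isomorphic by OpenAI \cite{OpenAI}, and a classification theory for reduced free products has emerged. Its central object is the \Cstar-algebra $\cS_\infty$ of a countably infinite free semicircular system. Following work of Hirshberg and Phillips \cite{HP}, Elliott, Li and Niu \cite{ELN} proved that reduced free products of tracial nuclear algebras satisfying the UCT are classified by the Elliott invariant \emph{after taking the free product with $\cS_\infty$}. So $\cS_\infty$ plays the part which the Jiang--Su algebra plays in nuclear classification, and one needs to know which algebras satisfy $A\cong A*\cS_\infty$. Adapting the method of \cite{OpenAI}, Shlyakhtenko \cite{Sh26} proved this for $A=A_1*A_2$ when both factors contain a Haar unitary, and further sufficient conditions appear in \cite{ELN}.

Finite dimensional algebras contain no Haar unitaries. For $\Cstar_q((\ZZ/2\ZZ)^{*n})$ one can sometimes get around this by grouping the generators into two families, but not if $n=3$, nor if $q$ is below or slightly above the simplicity threshold $\frac1{n-1}$. What is known in the whole simple range is the weaker property of selflessness, due to Klisse and Pagliero \cite{KP}. Our first main result says that the obvious necessary condition for absorption is also sufficient, and it allows for amalgamation. All algebras are separable and unital, all traces faithful and all free products reduced.

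\begin{introtheorem}[Theorem \ref{thm:absorption}]
\label{intro:absorption}
Let $A=A_1*_CA_2$ be a non-elementary amalgamated free product of tracial \Cstar-algebras over a finite dimensional subalgebra. Then $A\cong A*\cS_\infty$ if and only if $A$ is simple.
\end{introtheorem}

The term non-elementary is defined in Section \ref{sec:amalgams}. For $C=\CC$ it only excludes a trivial free factor and $\CC^2*\CC^2$. Combined with \cite{ELN}, Theorem \ref{intro:absorption} shows that \emph{all} simple non-trivial free products of tracial nuclear algebras satisfying the UCT are classified by the Elliott invariant, see Corollary \ref{cor:nuclear}. Our second main result is a classification in the presence of amalgamation. Its proof is independent of \cite{ELN} and of nuclear classification theory.

\begin{introtheorem}[Theorem \ref{thm:classification} and Corollary \ref{cor:virtually-free}]
\label{intro:classification}
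Let $A$ and $B$ be simple infinite dimensional unital \Cstar-algebras, each of which is Morita equivalent to an amalgamated free product of two finite dimensional tracial \Cstar-algebras. Then $A\cong B$ if and only if $\Ell(A)\cong\Ell(B)$. This class of algebras contains
\begin{itemize}
\item $\Cstar_r(G)$ for every non-trivial, finitely generated, virtually free icc group $G$, and
\item every simple Hecke \Cstar-algebra $\Cstar_{\mathbf q}(W)$ of a virtually free right-angled Coxeter group.
\end{itemize}
\end{introtheorem}

For instance, the two Coxeter groups which \cite{RS} could not tell apart by the Elliott invariant have isomorphic reduced \Cstar-algebras. Together with an analysis of the non-simple range, we obtain a full solution of the isomorphism problem considered in \cite[Theorem B]{RS}.

\begin{introtheorem}[Theorem \ref{thm:hecke}]
\label{intro:hecke}
Let $n\geq3$ and $q_1,q_2\in(0,1]$. The algebras $\Cstar_{q_1}((\ZZ/2\ZZ)^{*n})$ and $\Cstar_{q_2}((\ZZ/2\ZZ)^{*n})$ are isomorphic if and only if one of the following conditions holds.
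\begin{itemize}
\item $q_1=q_2$.
\item $q_1,q_2<\frac1{n-1}$.
\item $q_1,q_2>\frac1{n-1}$ are rational, and $\frac1{1+q_1}$ and $\frac1{1+q_2}$ have the same order in $\QQ/\ZZ$.
\end{itemize}
\end{introtheorem}

Let us describe the proof of Theorem \ref{intro:absorption}. The general strategy is that of \cite{OpenAI,Sh26}: a very small motion of the generators of $A$ can move very long words a long way, and this is used to bring a free semicircular element $s$ close to $A$. In \cite{Sh26} a single flow rotates $s$ into $A$. That requires a derivation whose value at its own conjugate variable is close to $1\ot1$, which is constructed inside a free group. Our new ingredient is to replace the rotation by a damping process. We only ask that the value in question be a bounded positive tensor $G$ which is not too small. Running the flow for a short time then multiplies $s$, modulo $A$, by $1-hG$ for some small $h$. Many such runs, each on much longer words than the previous one, make $s$ decay. Two estimates which are uniform in the word length make this work: a Bernstein inequality for amalgamated free products, and a square root bound for the gradient of an explicit sum of words. Neither uses a group structure, and simplicity enters only at the end.

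\subsection*{Organisation of the article}

Section \ref{sec:preliminaries} collects the facts we need about amalgams, semicircular systems and Hecke algebras. In Section \ref{sec:flows} we prove the Bernstein inequality and use it to control flows. Section \ref{sec:absorption} contains the proof of Theorem \ref{intro:absorption}. In Section \ref{sec:classification} we lift Tietze transformations of presentations of $\rK_0$ to \Cstar-algebras and obtain the classification theorem. Section \ref{sec:hecke} applies it to groups and Hecke algebras, completing the proofs of Theorems \ref{intro:classification} and \ref{intro:hecke}.

\section{Preliminaries}
\label{sec:preliminaries}

This section fixes our conventions and states the results from the literature on which we rely.

\begin{notation}
A \emph{tracial \Cstar-algebra} is a separable unital \Cstar-algebra with a faithful tracial state $\tau$. Inclusions and isomorphisms of tracial \Cstar-algebras preserve the trace. Since $\|x\|=\lim_k\tau((x^*x)^k)^{1/2k}$, a trace preserving $*$-homomorphism defined on a $*$-subalgebra is isometric. The letter $K$ stands for constants which may change from line to line.
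\end{notation}

\subsection{Amalgamated free products}
\label{sec:amalgams}

The amalgam $A=A_1*_CA_2$ is the tracial \Cstar-algebra generated by copies of $A_1$ and $A_2$ which are free with respect to the trace preserving conditional expectation $\rE_C$ onto $C$ (onto its weak closure, if $C$ is infinite dimensional). For $C\subset C'\subset A_1$ one has the associativity rule
\begin{equation}\label{eq:assoc}
A_1*_CA_2=A_1*_{C'}(C'*_CA_2).
\end{equation}

Assume now that $C$ is finite dimensional and put $A_\iota^\circ=A_\iota\cap\ker\rE_C$. A \emph{reduced word} of length $N$ is a product of $N$ letters taken alternately from $A_1^\circ$ and $A_2^\circ$. Elements of $C$ count as reduced words of length $0$. The span $\cA$ of the reduced words is the algebraic amalgamated free product, and $\Lambda\colon\cA\to\cA$ multiplies each reduced word by its length. An element of $\cA$ has \emph{length at most $N$} if it is a sum of reduced words of length at most $N$.

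Choose a minimal projection $p_j$ in each simple summand of $C$. In each space $p_jA_\iota^\circ p_k$ choose an $L^2$-orthogonal family of non-zero elements with dense span, in such a way that the union of these families is closed under adjoints. Their members are the \emph{edges} of type $\iota$ from $p_j$ to $p_k$. A \emph{path} is a sequence of consecutive edges of alternating types, and we identify it with its product. Since $p_jCp_k=\delta_{jk}\CC p_j$, paths are non-zero, and $\rE_C(\pi^*\pi')=0=\rE_C(\pi\pi'^*)$ for distinct paths. Multiplication by one letter affects only one letter of a reduced word. So if $\pi,\pi'$ are paths and $b\in\cA$ has length at most $l$, then
\begin{equation}\label{eq:overlap}
\rE_C(\pi b\pi'^*)=0\quad\text{unless $\pi'$ begins with $\pi$ deprived of its last $l$ edges.}
\end{equation}

A \emph{loop} at $p_j$ is a path from $p_j$ to $p_j$ whose first edge has type $1$ and whose last edge has type $2$. The amalgam is \emph{non-elementary} if there are two distinct loops of the same length at some $p_j$. For $C=\CC$ this means $(\dim A_1-1)(\dim A_2-1)\geq2$.

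\begin{lemma}\label{lem:non-elementary}
If $A_1$ and $A_2$ are finite dimensional and $A=A_1*_CA_2$ is simple and infinite dimensional, then the amalgam is non-elementary.
\end{lemma}
\begin{proof}
Consider the finite directed graph with vertices $p_j$ whose arrows are the paths of length two beginning with type $1$. It has a cycle, because $A$ is infinite dimensional. Suppose that the amalgam is elementary. Then each vertex has at most one first return loop, since two of them could be composed in two different orders. Hence there is a cycle $y$ which cannot be reached from any other cycle. View $y$ as a loop of length $d$ at a vertex $p$ and rescale it so that $\rE_C(yy^*)=p$.

Let $\cH_m\subset L^2(A)$ be the span of the sets $C\pi$, where $\pi$ is a path of length $m$ ending at $p$ with an edge of type $2$. By the choice of $y$, the dimension of $\cH_m$ is bounded. Right multiplication by $y$ is an isometry $\cH_m\to\cH_{m+d}$, hence a unitary for large $m$. It commutes with left multiplication, and an element of length at most $l<m$ maps $\cH_m$ into $\bigoplus_{|m'-m|\leq l}\cH_{m'}$. So the compression of $a\in\cA$ to $\bigoplus_m\cH_m$ is an eventually periodic band matrix. Passing to the corresponding two-sided periodic matrix gives a contractive unital $*$-homomorphism $\cA\to\rM_k(\mathrm C(\mathbb T))$ for some $k\geq 1$. Thus $A$ has a finite dimensional representation, which is a contradiction.
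\end{proof}

\subsection{Semicircular systems}
\label{sec:semicircular}

Let $s=s_1,s_2,\dotsc$ be free semicircular elements of variance one generating $\cS_\infty$. For a tracial \Cstar-algebra $A$ we write
\[
\Phi(A)=A*\cS_\infty,\qquad A^e=A\ot_{\min}A^{\mathrm{op}},\qquad \vphi=\id\ot\tau\colon A^e\to A .
\]
Thus $(a\ot b)(a'\ot b')=aa'\ot b'b$, and we put $(a\ot b)\sh x=axb$. The formula $(a\ot b)^\dagger=b^*\ot a^*$ defines a conjugate linear $*$-automorphism of $A^e$, whose fixed points are called \emph{real}. If $\mu$ is real, then $\mu\sh s$ is self-adjoint. Put
\[
|\mu|=\max\big\{\|(\id\ot\tau)(\mu\mu^*)\|,\|(\tau\ot\id)(\mu\mu^*)\|\big\}^{1/2},
\]
so that $|\mu|\leq\|\mu\|$ and $|\mu\nu|\leq|\mu|\,\|\nu\|$. For $x=\mu\sh s$, the two slices in this formula are $\rE_A(xx^*)$ and $\rE_A(x^*x)$.

We use the theory of $A$-valued semicircular systems \cite{Sh99}. In the Fock model $s_j=L_j+L_j^*$ with $L_i^*aL_j=\delta_{ij}\tau(a)$, which gives
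\begin{equation}\label{eq:khintchine}
\|\mu\sh s\|\leq2|\mu|\qquad\text{and}\qquad\Big\|\sum_j\mu_j\sh s_j\Big\|\leq2\Big\|\sum_j\mu_j\mu_j^*\Big\|^{1/2}.
\end{equation}
The space $L^2(\Phi(A))$ is an orthogonal sum of $A$-bimodules called \emph{chaoses}. The chaos of order $k$ is spanned by the reduced words in $A$ and the Chebyshev polynomials $U_i(s_j)$ whose total degree is $k$. The joint distribution of $A$ and a self-adjoint family in the first chaos is determined by the covariances $a\mapsto\rE_A(xay)$. If these factor through $\rE_C$ and take values in $C$, for some finite dimensional $C\subset A$, then the family is free from $A$ over $C$. We need three standard instances of this, see also \cite{VDN}.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} Let $(e^j_{kl})_{k,l\leq n_j}$ be matrix units for the simple summands of $C$ and let
\[
\omega=\sum_j\big(n_j\tau(e^j_{11})\big)^{-1/2}\sum_{k,l}e^j_{kl}\ot e^j_{lk}.
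\]
This tensor is real and self-adjoint. The element $s_C=\omega\sh s$ commutes with $C$ and satisfies $\rE_A(s_Cas_C)=\rE_C(a)$. So the $\omega\sh s_j$ are semicircular of variance one, and the algebras $C\ot\Cstar(\omega\sh s_j)$ and $A$ are free over $C$. Reduced words over $C$ in $A$ and the $U_i(\omega\sh s_j)$ again lie in the chaos given by their total degree.
\item\label{S2} For a non-zero projection $p\in A$, the $ps_jp$ form a free semicircular system in $p\Phi(A)p$, free from $pAp$.
\item\label{S3} Let $0<\tau(p)<\tau(1-p)$ and $c=(1-p)sp$. In the respective corners, $c^*c$ is free from $pAp$ and $cc^*$ is free from $(1-p)A(1-p)$. The distribution of $c^*c$ is a Marchenko--Pastur law without atoms, whose support is an interval not containing $0$. In particular $\Cstar(c^*c)\cong\Cstar(s)$ as tracial \Cstar-algebras.
\end{enumerate}

Isomorphisms will come from the following form of Elliott's intertwining argument.

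\begin{proposition}[See {\cite[Proposition 1.2]{Sh26}}]\label{prop:intertwining}
Let $A\subset B$ be a unital inclusion of tracial \Cstar-algebras. Assume that for every finite $F\subset A$, every $z\in B$ and every $\varepsilon>0$ some trace preserving automorphism $\gamma$ of $B$ moves $F$ by less than $\varepsilon$ and satisfies $\operatorname{dist}(\gamma(z),A)<\varepsilon$. Then the inclusion is a point-norm limit of isomorphisms $A\to B$.
\end{proposition}

\subsection{K-theory and Hecke algebras}
\label{sec:k-theory}

By the six-term exact sequence of Fima and Germain \cite{FG}, the inclusion $A\subset\Phi(A)$ is an isomorphism in K-theory, and for finite dimensional $A_1$ and $A_2$ there is an exact sequence
\begin{equation}\label{eq:FG}
0\to\rK_1(A_1*_CA_2)\to\rK_0(C)\to\rK_0(A_1)\oplus\rK_0(A_2)\to\rK_0(A_1*_CA_2)\to0 .
\end{equation}
The algebra $\Phi(A)$ is always selfless, see for example \cite[Corollary E]{KP}. By \cite[Theorem 3.1]{Robert} it is therefore simple, has a unique trace, stable rank one and strict comparison. In particular, every $x\in\rK_0(A)$ with $\tau_*(x)>0$ is the class of a projection over $\Phi(A)$, which is unique up to Murray--von Neumann equivalence.

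Let $(W,S)$ be a right-angled Coxeter system, with $S$ finite and non-empty, let $\Gamma$ be its commutation graph and let $\mathbf q\in(0,1]^S$. The Hecke \Cstar-algebra $\Cstar_{\mathbf q}(W)$ is the reduced graph product over $\Gamma$ of copies of $\CC^2$ with weights $\frac1{1+q_v}$ and $\frac{q_v}{1+q_v}$, $v\in S$, see \cite[Section 2]{RS}. For $\mathbf q=\mathbf 1$ it is $\Cstar_r(W)$. For each vertex $v$, it is the amalgam of the Hecke \Cstar-algebras of $\mathrm{Star}(v)$ and $\Gamma\setminus v$ over that of $\mathrm{Link}(v)$ \cite{CF}. By \cite[Theorem A and Proposition 4.6]{RS}, its $\rK_1$-group vanishes, and its $\rK_0$-group has a basis indexed by the cliques $\Delta$ of $\Gamma$. The basis element of $\Delta$ has trace $\prod_{v\in\Delta}(1+q_v)^{-1}$, and the empty clique gives the unit.

\section{A Bernstein inequality for amalgamated free products}
\label{sec:flows}

In this section we show that differentiating an element of length $N$ costs a factor $\sqrt N$ in operator norm, and we apply this to flows on $A*\Cstar(s)$. Throughout, $A=A_1*_CA_2$ with $C$ finite dimensional, and $\cA^e\subset A^e$ is the algebraic tensor product of $\cA$ with its opposite. A tensor has length at most $N$ if it is a sum of tensors $w\ot w'$ of reduced words whose lengths add up to at most $N$.

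We begin with a consequence of the radial multiplier estimates of Haagerup and M\"oller \cite{HM} and Deprez \cite{Deprez}. For completeness we include the argument for the one multiplier we need.

\begin{lemma}\label{lem:multiplier}
If $x\in\cA$ has length at most $N\geq 1$ and $1\leq z\leq1+\frac1N$, then $\|z^\Lambda(x)\|\leq50\|x\|$.
\end{lemma}
\begin{proof}
Let $P_k$ be the projection of $L^2(A)$ onto the words of length $k$. If $x$ is a reduced word of length $l$, then $P_{k'}xP_k=0$ unless $|k-k'|\leq l\leq k+k'$. Write $k+k'-l=2m+\epsilon$ with $\epsilon\in\{0,1\}$. The block $P_{k'}xP_k$ leaves the last $m$ letters of a word untouched, modifies the preceding letter within its type if $\epsilon=1$, annihilates all other letters and creates new ones in their place.

Let $V_m\colon L^2(A)\to L^2(A)\ot_CL^2(A)$ be the partial isometry which splits off the last $m$ letters and kills shorter words. Let $Q_{m,\iota}$ project onto the words whose $(m+1)$-st letter from the right exists and lies in $A_\iota$. Define contractions
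\[
\Psi_{2m}(x)=V_m^*(x\ot1)V_m,\qquad\Psi_{2m+1}(x)=\sum_{\iota=1,2}Q_{m,\iota}\Psi_{2m}(x)Q_{m,\iota}.
\]
By the description above, $P_{k'}\Psi_j(x)P_k$ equals $P_{k'}xP_k$ if $j\leq k+k'-l$ and vanishes otherwise. (If $k+k'-l=2m$, the last annihilated letter and the last created letter have different types whenever both exist.) For complex $|z|<1$ fix a square root of $z$ and put $D_j=\sum_{k\geq j/2}z^{k-j/2}P_k$. Comparing blocks, we find
\[
z^\Lambda(x)=D_0xD_0+(1-z)\sum_{j\geq1}D_j\Psi_j(x)D_j\qquad(x\in\cA).
\]
As $\sum_j|D_j|^2\leq(1-|z|)^{-1}$, this gives $\|z^\Lambda(x)\|\leq\big(1+\frac{|1-z|}{1-|z|}\big)\|x\|$.

If $x$ has length at most $N$, then $g(z)=(z^\Lambda(x)-x)/(z-1)$ is a polynomial of degree less than $N$, and it is bounded by $3(N+1)\|x\|$ on the circle $|z|=\frac N{N+1}$. By the maximum principle for $z^{-N}g(z)$ outside this circle, $\|g(z)\|\leq3\mathrm e^2(N+1)\|x\|$ for $1\leq z\leq1+\frac1N$. The lemma follows.
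\end{proof}

We use an amalgamated version of Voiculescu's liberation gradient \cite{Voi99}. It is the linear map $\nabla\colon\cA\to\cA^e$ determined by $\nabla(xy)=(1\ot y)\nabla x+(x\ot1)\nabla y$ and
\[
\nabla a=\mathrm i(1\ot a-a\ot1)\omega\quad(a\in A_1),\qquad\nabla a=0\quad(a\in A_2).
\]
It satisfies $\nabla(x^*)=(\nabla x)^\dagger$. On a reduced word we have
\begin{equation}\label{eq:cuts}
\nabla(x_1\dotsm x_N)\sh s=\mathrm i\sum_k\pm\,x_1\dotsm x_k\,s_C\,x_{k+1}\dotsm x_N,
\end{equation}
where $k$ runs through the cuts which are followed (sign $+$) or preceded (sign $-$) by a letter from $A_1$. Each cut is an $L^2$-isometry, and different cuts have orthogonal ranges. Hence the $L^2$-adjoint $\nabla^*$ sends $(w\ot w')\omega$ to $\pm\mathrm i\,ww'$ or to $0$, for reduced words $w,w'$. Moreover $\nabla^*\mu$ does not change when $\mu$ is multiplied on the right by the support projection of $\omega$, which lies in $(C\ot C^{\mathrm{op}})\omega$. So $\nabla^*$ maps $\cA^e$ into $\cA$ without increasing length, and
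\begin{equation}\label{eq:eigen}
\nabla^*\nabla w=Nw\quad\text{for reduced words $w$ of even length $N$.}
\end{equation}
The next proof is based on the deformation of Ioana, Peterson and Popa \cite{IPP}.

\begin{proposition}\label{prop:bernstein}
There is a universal constant $K$ such that for $x\in\cA$ and $\mu\in\cA^e$ of length at most $N\geq1$,
\[
|\nabla x|\leq K\sqrt N\,\|x\|\qquad\text{and}\qquad\|\nabla^*\mu\|\leq K\sqrt N\,\|\mu\| .
\]
\end{proposition}
\begin{proof}
Let $t=\frac1{2\sqrt N}$ and $u_\iota=\exp(\mathrm it\,\omega\sh s_\iota)$ for $\iota=1,2$. By \ref{S1} there is a trace preserving embedding $\theta\colon A\to\Phi(A)$ with $\theta(a)=u_\iota au_\iota^*$ for $a\in A_\iota$. The Chebyshev expansion of $u_\iota$ begins with $r+\mathrm i\sigma\,\omega\sh s_\iota$, where $r=\tau(\cos ts)\geq1-t^2/2$ and $\sigma=\tau(s\sin ts)\geq t/2$. In particular $1\leq r^{-2}\leq1+\frac1N$.

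Insert these expansions into $\theta(w)$, for a reduced word $w$. All resulting terms are reduced words over $C$. Comparing those of degree one with \eqref{eq:cuts}, we see that the orthogonal projection of $\theta(y)$ onto the closed span of $AsA$ is
\[
\tfrac\sigma r\,\nabla\big(r^{2\Lambda}(y)\big)\sh s\qquad(y\in\cA).
\]
This projection is $A$-bimodular, so it decreases both $A$-valued inner products. Taking $y=r^{-2\Lambda}(x)$ and applying Lemma \ref{lem:multiplier}, we obtain $|\nabla x|\leq\frac2t\|y\|\leq\frac{100}t\|x\|$. Further, by \eqref{eq:khintchine} every $y\in\cA$ satisfies
\[
|\langle y,r^{2\Lambda}(\nabla^*\mu)\rangle|=\tfrac r\sigma|\langle\theta(y),\mu\sh s\rangle|\leq\tfrac4t\|y\|_1\|\mu\| .
\]
So $\|r^{2\Lambda}(\nabla^*\mu)\|\leq\frac4t\|\mu\|$, and Lemma \ref{lem:multiplier} gives the second inequality.
\end{proof}

We also need to know that $\nabla^*$ is almost a module map.

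\begin{lemma}\label{lem:module}
For every $\nu\in\cA^e$ there is $K_\nu$ such that $\|\nabla^*(\nu\mu)-\nu\sh\nabla^*\mu\|\leq K_\nu\|\mu\|$ for all $\mu\in\cA^e$.
\end{lemma}
\begin{proof}
We may assume $\nu=a\ot b$. By the Leibniz rule, the inner product of $x\in\cA$ with $a(\nabla^*\mu)b-\nabla^*(\nu\mu)$ equals $\langle(1\ot xb^*)\nabla(a^*)+(a^*x\ot1)\nabla(b^*),\mu\rangle$. This is at most $K_\nu\|x\|_1\|\mu\|$ in absolute value.
\end{proof}

Put $B=A*\Cstar(s)$ and let $\cB$ be the $*$-algebra generated by $\cA$ and $s$. For a real tensor $\xi\in\cA^e$, the element $\zeta=\nabla^*(\xi^*)$ is self-adjoint and satisfies $\tau(a\zeta)=(\tau\ot\tau)((\nabla a)\xi)$ for $a\in\cA$. We define a $*$-derivation $\delta_\xi$ of $\cB$ by
\[
\delta_\xi(a)=((\nabla a)\xi)\sh s\quad(a\in\cA),\qquad\delta_\xi(s)=-\nabla^*(\xi^*).
\]
The flows generated by such derivations are due to Voiculescu \cite{Voi02} and Shlyakhtenko \cite{Sh09,Sh26}. We recall their construction in our setting.

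\begin{proposition}\label{prop:flow}
We have $\tau\circ\delta_\xi=0$, and there is a one-parameter group $(\beta_t)$ of trace preserving automorphisms of $B$ such that $\frac{d}{dt}\beta_t(x)=\beta_t(\delta_\xi(x))$ in norm for all $x\in\cB$.
\end{proposition}
\begin{proof}
Write $\delta=\delta_\xi$. The functional $\tau\circ\delta$ vanishes on commutators and on $\cA$. It vanishes on $\CC[s]$, because $\tau(\zeta)=0$. It remains to consider $w=a_1U_{n_1}(s)\dotsm a_kU_{n_k}(s)$ with $\tau(a_i)=0$ and $n_i\geq1$. Let $m=\sum_in_i$, and recall that $\delta(U_n(s))=-\sum_{i+j=n-1}U_i(s)\zeta U_j(s)$. After a cyclic permutation, each term of $\tau(\delta(w))$ pairs either $s$ with the chaos of order $m$, or $\zeta$ with the chaos of order $m-1$. So all terms vanish unless $w=a_1s$, in which case $\tau(\delta(w))=(\tau\ot\tau)((\nabla a_1)\xi)-\tau(a_1\zeta)=0$.

Call $s/2$ and the contractions in $A_1\cup A_2$ generators. There are $K,d\geq 1$ such that $\delta$ maps each generator to a linear combination of products of at most $d+1$ generators, with coefficients of absolute sum at most $K$. So a product $x$ of $m$ generators satisfies $\|\delta^k(x)\|\leq K^km(m+d)\dotsm(m+(k-1)d)$. Thus $\beta_t=\sum_kt^k\delta^k/k!$ converges pointwise on $\cB$ for $|t|<1/(Kd)$. It is a trace preserving $*$-homomorphism, and hence extends to $B$. Rearranging the double series shows $\beta_t\beta_{t'}=\beta_{t+t'}$ for small $t,t'$. So the $\beta_t$ are automorphisms and extend to a one-parameter group.
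\end{proof}

\begin{corollary}\label{cor:third-order}
There is a universal constant $K$ such that $\|\delta_\xi(\mu\sh s)\|\leq K\sqrt N\,\|\xi\|\,\|\mu\|$ whenever $\xi,\mu\in\cA^e$ have length at most $N\geq1$ and $\xi$ is real.
\end{corollary}
\begin{proof}
Let $y=\mu\sh s$. Then $\delta_\xi(y)=y_0+y_2$ with $y_0\in\cA$ and $y_2$ in the second chaos. Since $\tau\circ\delta_\xi=0$, for $x\in\cA$ we have
\[
\langle y_0,x\rangle=-\langle y,\delta_\xi(x)\rangle=-\langle\mu\xi^*,\nabla x\rangle .
\]
So $y_0=-\nabla^*(\mu\xi^*)$, and Proposition \ref{prop:bernstein} gives the required bound for $y_0$.

By \eqref{eq:assoc} we have $B=A_1*_C(A_2*\Cstar(s))$. The gradient $\nabla_B$ of this amalgam extends $\nabla$ and kills $s$, and $y$ has length at most $N+1$ in it. Put $y'=((\nabla_By)\xi)\sh s_2$. By \eqref{eq:khintchine} and Proposition \ref{prop:bernstein} for $B$,
\[
\|y'\|\leq2|\nabla_By|\,\|\xi\|\leq K\sqrt N\|\mu\|\,\|\xi\| .
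\]
Let $\tilde s=(s_1+s_2)/\sqrt2$. The conditional expectation onto $A*\Cstar(\tilde s)$ sends both $s_1bs_2$ and $s_2bs_1$ to $\frac12(\tilde sb\tilde s-\tau(b))$, for $b\in A$. It therefore sends $2y'$ to the copy of $y_2$ in which $s$ is replaced by $\tilde s$. Hence $\|y_2\|\leq2\|y'\|$.
\end{proof}

\section{Simple amalgams absorb semicircular systems}
\label{sec:absorption}

In this section we prove Theorem \ref{intro:absorption}. We first construct elements $X_n$ of length of order $n$ whose gradient has norm of order $\sqrt n$, then bound this gradient from below, and finally run the damping process. Throughout, $A=A_1*_CA_2$ is non-elementary and $C$ is finite dimensional. Constants may depend on $A$ and on the following choice of loops, but never on $n$.

\begin{lemma}\label{lem:marker}
There are three loops $y_0,y_1,y_2$ of the same length at some vertex $p$ with the following property. For $i,j\in\{0,1\}$, the path $y_2$ occurs in $y_iy_2y_j$ only in the middle, and it does not occur in $y_iy_j$, $(y_iy_j)^*$ or $(y_iy_2y_j)^*$.
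\end{lemma}
\begin{proof}
Let $a\neq b$ be loops of the same length at $p$. Put $y_0=a^M$ and $y_1=b^M$, and look for $y_2$ among the $2^M$ products of $M$ factors from $\{a,b\}$. There are $O(M)$ possible places for a forbidden occurrence. An occurrence at a given place of $y_iy_j$ or $(y_iy_j)^*$ determines $y_2$. By periodicity, so does an occurrence at a given place of $y_iy_2y_j$ other than the middle. An occurrence at a given place of $(y_iy_2y_j)^*$ prescribes an initial or final segment of $y_2$ and forces the remaining segment to be self-adjoint. Then $y_2$ is determined by at most $M/2+3$ of its factors. So only $O(M2^{M/2})$ candidates are excluded, and it suffices to take $M$ large.
\end{proof}

\begin{notation}
Let $d$ be the length of the loops $y_i$, and rescale them so that $\rE_C(y_i^*y_j)=\rE_C(y_iy_j^*)=\delta_{ij}p$. For operators $\alpha_0,\alpha_1,\alpha_2$ and a word $w=i_1\dotsm i_k$ over $\{0,1,2\}$ write $\alpha_w=\alpha_{i_1}\dotsm\alpha_{i_k}$ and $\alpha_w^*=(\alpha_w)^*$, with $\alpha_\emptyset=1$. The reversed word is denoted by $\overline w$. Put
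\[
\cW_n=\{v2v:v\in\{0,1\}^n\},\qquad Y_n=2^{-n/2}\sum_{w\in\cW_n}y_w,\qquad X_n=Y_n+Y_n^*,
\]
\[
N_n=(2n+1)d,\qquad T_n=\nabla X_n,\qquad H_n=T_nT_n^*/N_n .
\]
The tensors $T_n$ and $H_n$ are real, and $\nabla^*T_n=N_nX_n$ by \eqref{eq:eigen}.
\end{notation}

The repetition of $v$ will give the upper bound for $T_n$, and the marker $2$ will give the lower bound. Call $(\alpha_0,\alpha_1,\alpha_2)$ a \emph{creation family} if there is a projection $P$ with $\alpha_i^*\alpha_j=\delta_{ij}P$ and $P\alpha_i=\alpha_i$. Call a set $\cV$ of words of equal length \emph{spread} if the following holds for every interval $J$ of $j$ positions, $0\leq j\leq n$: a word of $\cV$ is determined by its letters outside $J$, and at most $2^{n+1-j}$ words of $\cV$ have prescribed letters in $J$. Any $n$ cyclically consecutive positions of $v2v$ contain at most one copy of each letter of $v$. Hence $\cW_n$ is spread. So is each set obtained from $\cW_n$ by applying a fixed cyclic rotation, keeping only the words with a given last letter, and deleting that letter.

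\begin{lemma}\label{lem:two-legs}
Let $(\alpha_i)$ and $(\beta_i)$ be creation families, $M\in\{2n,2n+1\}$ and $0\leq j\leq n+1$. Let $D_u$, indexed by the words of length $j$, be operators on the tensor product Hilbert space with $\sum_uD_u^*D_u\leq1$. For $0\leq k\leq M-j$ let $\cV_k$ be a spread set of words of length $M$, and put
\[
Z_k=2^{-n/2}\sum_{\substack{w'uw''\in\cV_k\\|w'|=k,\ |u|=j}}(\alpha_{w'}\ot\beta_{\overline{w''}})D_u .
\]
Then $\|\sum_kZ_k\|\leq K\sqrt{n(j+1)}\,2^{-j/2}$ for a universal constant $K$.
\end{lemma}
\begin{proof}
The operator $Z_k$ is the product of the contractive row $(\alpha_{w'}\ot\beta_{\overline{w''}})$, a scalar matrix with entries $0$ and $2^{-n/2}$, and the contractive column $(D_u)$. The scalar matrix has at most $3$ non-zero entries in each row and at most $2^{n+2-j}$ in each column. So $\|Z_k\|\leq4\cdot2^{-j/2}$. If $j>n/2$, the triangle inequality finishes the proof.

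Let $j\leq n/2$ and $0<g=k'-k\leq n/2$. The term of $Z_k^*Z_{k'}$ indexed by $(w,\tilde w)\in\cV_k\times\cV_{k'}$ vanishes unless $w$ and $\tilde w$ agree outside the interval $(k,k'+j]$. This interval has at most $n$ positions, so each $\tilde w$ has at most one partner $w$. The corresponding term is $2^{-n}D_u^*(\alpha_x\ot1)$ times a contraction, where $u$ is the middle part of $w$ and $x$ is the part of $\tilde w$ in $(k,k']$. Let $n_x$ be the number of $\tilde w$ with a given $x$. Then $n_x\leq2^{n+1-g}$ and $\sum_xn_x\leq2^{n+1}$. The $\alpha_x$ have orthogonal ranges and there are $3^j$ words $u$, whence
\[
\|Z_k^*Z_{k'}\|\leq3^j\,2^{-n}\Big(\sum_xn_x^2\Big)^{1/2}\leq2\cdot3^j\,2^{-g/2}.
\]
Split the range of $k$ into four sets of diameter at most $n/2$. On each of them
\[
\Big\|\sum_kZ_k\Big\|^2\leq\sum_{k,k'}16\min\{2^{-j},3^j2^{-|k-k'|/2}\}\leq Kn(j+1)2^{-j}.\qedhere
\]
\end{proof}

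To apply the lemma we split words into creation and annihilation parts, as in the Khintchine inequalities of Ricard and Xu \cite{RX}. Let $P'$ be the projection of $L^2(A)$ onto the span of the reduced words $pw$ which begin in $A_2$, and let $P=p-P'$. Then $\ell_i=y_iP$ and $m_i=y_i^*P'$ are creation families, with projections $P$ and $P'$ respectively. With $\kappa_i=Py_iP'$ we have $y_i=\ell_i+\kappa_i+m_i^*$. The products $\kappa_i\ell_j$, $\kappa_i\kappa_j$, $m_i^*\ell_j$ and $m_i^*\kappa_j$ vanish. Right multiplication $\rho(y_i)$ decomposes in the same way as $\tilde\ell_i+\tilde\kappa_i+\tilde m_i^*$. Therefore
\begin{equation}\label{eq:triangular}
y_v=\sum_{\substack{v=w_1w_2w_3\\|w_2|\leq1}}\ell_{w_1}\kappa_{w_2}m_{\overline{w_3}}^*,\qquad
\rho(y_v)=\sum_{\substack{v=w_4w_5w_6\\|w_5|\leq1}}\tilde\ell_{\overline{w_6}}\tilde\kappa_{w_5}\tilde m_{w_4}^* .
\end{equation}

\begin{proposition}\label{prop:upper}
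We have $\|T_n\|\leq K\sqrt n$. In particular, $(H_n)$ and $(X_n)$ are bounded.
\end{proposition}
\begin{proof}
Since $T_n=\nabla Y_n+(\nabla Y_n)^\dagger$, it suffices to estimate $\nabla Y_n$. Represent $A^e$ faithfully on $L^2(A)\ot L^2(A)$ by left and right multiplication. By the Leibniz rule and \eqref{eq:triangular},
\[
\nabla Y_n=2^{-n/2}\sum\big(\ell_{w_1}\kappa_{w_2}m^*_{\overline{w_3}}\ot\tilde\ell_{\overline{w_6}}\tilde\kappa_{w_5}\tilde m^*_{w_4}\big)\nabla y_i .
\]
The sum runs over all factorisations $w_1w_2w_3\,i\,w_4w_5w_6$ of words in $\cW_n$ in which $i$ is a letter and $|w_2|,|w_5|\leq1$. Put $u=w_2w_3iw_4w_5$ and $u'=w_5w_6w_1w_2$, so that $|u|+|u'|\leq2n+3$.

Group the terms with $|u|\leq n+1$ according to the lengths of $w_2,w_3,w_4,w_5$. Each group has the form treated in Lemma \ref{lem:two-legs}, with $j=|u|$, $\alpha=\ell$, $\beta=\tilde\ell$, $\cV_k=\cW_n$ and
\[
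D_u=(\kappa_{w_2}m^*_{\overline{w_3}}\ot\tilde\kappa_{w_5}\tilde m^*_{w_4})\nabla y_i .
\]
Here $\sum_uD_u^*D_u\leq K$, because the operators $m_{\overline{w_3}}\ot\tilde m_{w_4}$ have orthogonal ranges.

The remaining terms have $|u'|\leq n+1$. Group them according to $i$ and the lengths of $w_5,w_6,w_1,w_2$. The adjoint of such a term is
\[
2^{-n/2}(\nabla y_i)^*(m_{\overline{w_3}}\ot\tilde m_{w_4})D_{u'},\qquad D_{u'}=\kappa_{w_2}^*\ell_{w_1}^*\ot\tilde\kappa_{w_5}^*\tilde\ell^*_{\overline{w_6}},
\]
and again $\sum_{u'}D_{u'}^*D_{u'}\leq K$. The word $w_4u'w_3i$ is a cyclic rotation of the original word, so for fixed $k=|w_4|$ the words $w_4u'w_3$ form a spread set. After exchanging the tensor factors, Lemma \ref{lem:two-legs} applies with $j=|u'|$, $\alpha=\tilde m$ and $\beta=m$.

For each $j$ there are $O(j+1)$ groups. Hence $\|\nabla Y_n\|\leq K\sqrt n\sum_j(j+1)^{3/2}2^{-j/2}$. Finally, $X_n=\nabla^*T_n/N_n$ is bounded by Proposition \ref{prop:bernstein}.
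\end{proof}

\begin{proposition}\label{prop:lower}
There is a non-zero positive $H\in A^e$ such that for every $\eta\in\cA^e$ and $\varepsilon>0$ we have $\vphi(\eta H_n\eta^*)\geq\vphi(\eta H\eta^*)-\varepsilon$ for all large $n$.
\end{proposition}
\begin{proof}
Let $R_k=2^{-k}\sum y_vy_v^*$ and $R_k'=2^{-k}\sum y_v^*y_v$, the sums running over $v\in\{0,1\}^k$. We first show that these sequences converge. Decompose the row $2^{-k/2}(y_v)_v$ according to \eqref{eq:triangular}. The part with $|w_1|=c$ has norm at most $K2^{-c/2}$, so the row is bounded uniformly in $k$. The row $2^{-k/2}(y_vP)_v$ has norm $2^{-k/2}$. Since $P'(R_1-p)P'=0$, it follows that
\[
R_{k+1}-R_k=2^{-k}\sum_vy_v(R_1-p)y_v^*=O(2^{-k/2}).
\]
So $R_k\to R$ in norm, and by symmetry $R_k'\to R'$. Both limits are positive and have trace $\tau(p)$. We put $H=(4d\,\tau(p))^{-1}R\ot R'$.

By \eqref{eq:cuts}, the element $\Xi=T_n\sh s$ is a linear combination of terms $\tilde\pi's_C\tilde\pi''$, where $\tilde\pi'\tilde\pi''$ is one of the paths $y_w$, $y_w^*$ with $w\in\cW_n$. For $1\leq k\leq n/2$ we single out the terms
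\[
\Xi_k=\mathrm i\,2^{-n/2}\sum_{v'\in\{0,1\}^k}\ \sum_{v''\in\{0,1\}^{n-k}}y_{v'}\,s_C\,y_{v''2v'v''} .
\]
Let $b\in\cA$ have length at most $n/2$ and put $\pi''=y_{v''2v'v''}$. We have
\[
\rE_A\big(y_{v'}s_C\pi''\,b\,(\tilde\pi's_C\tilde\pi'')^*\big)=y_{v'}\rE_C(\pi''b\tilde\pi''^*)\tilde\pi'^* .
\]
By \eqref{eq:overlap} this vanishes unless $\tilde\pi''$ begins with $y_{v''2v'}$. By Lemma \ref{lem:marker}, that forces $\tilde\pi'=y_{v'}$ and $\tilde\pi''=\pi''$. Further, $y_{v''}$ and $y_{v''}b$ lie in the range of $P$, on which the $y_i$ act isometrically. So $\rE_C(\pi''b\pi''^*)=\tau(p)^{-1}\tau(y_{v''}by_{v''}^*)\,p$. Summing up, we obtain $\rE_A(\Xi_kb\,\Xi_{k'}^*)=0$ for $k\neq k'$ and
\[
\rE_A(\Xi_kb\,\Xi^*)=\rE_A(\Xi_kb\,\Xi_k^*)=\tau(p)^{-1}\tau(R'_{n-k}b)R_k .
\]

Write $\eta=\sum_ia_i\ot b_i$ and apply these identities to $b=b_ib_j^*$, for large $n$. They show that the elements $\eta\sh\Xi_k$ and $\eta\sh(\Xi-\sum_k\Xi_k)$ are pairwise orthogonal for the inner product $\rE_A(xy^*)$, and that
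\[
\vphi(\eta T_nT_n^*\eta^*)\geq\sum_{k}\rE_A\big((\eta\sh\Xi_k)(\eta\sh\Xi_k)^*\big)=\tau(p)^{-1}\sum_{1\leq k\leq n/2}\vphi\big(\eta(R_k\ot R'_{n-k})\eta^*\big).
\]
After division by $N_n$, the right hand side converges to $\vphi(\eta H\eta^*)$.
\end{proof}

We can now put these estimates together with the flows of Section \ref{sec:flows}.

\begin{theorem}\label{thm:absorption}
Let $A=A_1*_CA_2$ be a non-elementary amalgam of tracial \Cstar-algebras over a finite dimensional subalgebra. If $A$ is simple, then the inclusion $A\subset\Phi(A)$ is a point-norm limit of trace preserving isomorphisms. Conversely, if $A\cong\Phi(A)$, then $A$ is simple.
\end{theorem}
\begin{proof}
The converse holds because $\Phi(A)$ is simple. Assume that $A$ is simple. Then so is $A^e$ \cite{Takesaki}, and there are $\nu_1,\dotsc,\nu_r\in\cA^e$ with
\begin{equation}\label{eq:full}
\sum_{i=1}^r\nu_iH\nu_i^*\geq1 .
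\end{equation}
We may take them real, since $\nu H\nu^*\leq2\nu'H\nu'^*+2\nu''H\nu''^*$ for $\nu=\nu'+\mathrm i\nu''$. From now on constants may also depend on these tensors.

\emph{One damping step.} Let $\nu$ be one of the $\nu_i$ and let $\eta\in\cA^e$ be a real contraction. Put
\[
\xi_n=T_n^*\nu^*/N_n,\qquad\delta_n=\delta_{\xi_n},\qquad G_n=\nu H_n\nu^* .
\]
By Proposition \ref{prop:upper} we have $\|\xi_n\|\leq Kn^{-1/2}$ and $0\leq G_n\leq K$. In particular $\delta_n(a)\to0$ for each $a\in\cA$. Lemma \ref{lem:module} gives $\delta_n(s)=-\nu\sh X_n+o(1)$, and $\delta_n(X_n)=(H_n\nu^*)\sh s$ by definition. As $(X_n)$ is bounded, the Leibniz rule yields
\[
\delta_n(\eta\sh s)=-(\eta\nu)\sh X_n+o(1),\qquad\delta_n((\eta\nu)\sh X_n)=(\eta G_n)\sh s+o(1)
\]
in norm. For large $n$ both $\xi_n$ and $\eta G_n$ have length at most $3N_n$. So Corollary \ref{cor:third-order} shows that $\|\delta_n((\eta G_n)\sh s)\|\leq K$ for large $n$, with $K$ \emph{independent of $\eta$}. Let $h>0$, and let $\beta_n$ be the flow of $\delta_n$ at time $\sqrt{2h}$. Integrating three times, we find that $\beta_n\to\id$ pointwise on $A$, and that for all large $n$
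\begin{equation}\label{eq:step}
\big\|\beta_n(\eta\sh s)+\sqrt{2h}\,(\eta\nu)\sh X_n-(\eta(1-hG_n))\sh s\big\|\leq Kh^{3/2}.
\end{equation}
Here $K$ depends neither on $\eta$ nor on $h$, and the middle term lies in $\cA$.

\emph{Iteration.} Fix a finite set $F\subset A$, and let $h<1$ be so small that $hG_n\leq1$ for all $n$ and all choices of $\nu$. Start with $\gamma_0=\id$, $a_0=0$ and $\eta_0=1$. In the $j$-th step use $\eta=\eta_{j-1}$ and $\nu=\nu_i$ with $i\equiv j\bmod r$. Choose $n$ so large that \eqref{eq:step} holds, that $\beta_n$ moves $F\cup\{a_{j-1}\}$ by at most $h^{3/2}$, and that
\[
\vphi(\eta G_n\eta^*)\geq\vphi(\eta\nu H\nu^*\eta^*)-h .
\]
The last condition can be met by Proposition \ref{prop:lower}. Then put
\[
\gamma_j=\beta_n\gamma_{j-1},\qquad a_j=a_{j-1}-\sqrt{2h}\,(\eta\nu)\sh X_n,\qquad\eta_j=\eta(1-hG_n).
\]
Each $\eta_j$ is a real contraction. By induction, $\gamma_j$ moves $F$ by at most $jh^{3/2}$, and
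\[
\|\gamma_j(s)-a_j-\eta_j\sh s\|\leq Kjh^{3/2}.
\]
Since $(1-hG_n)^2\leq1-hG_n$, we have
\[
\vphi(\eta_j\eta_j^*)\leq\vphi(\eta_{j-1}\eta_{j-1}^*)-h\,\vphi(\eta_{j-1}\nu H\nu^*\eta_{j-1}^*)+h^2 .
\]
Add $r$ consecutive inequalities, and use $\|\eta_j-\eta_{j-1}\|\leq Kh$ together with \eqref{eq:full}. This gives
\[
\vphi(\eta_{j+r}\eta_{j+r}^*)\leq(1-h)\vphi(\eta_j\eta_j^*)+Kh^2 .
\]
As $\eta_j$ is real, $|\eta_j|^2=\|\vphi(\eta_j\eta_j^*)\|$. So for $j=r\lceil h^{-5/4}\rceil$ we get $|\eta_j|^2\leq\exp(-h^{-1/4})+Kh$, while $jh^{3/2}\leq Kh^{1/4}$. Let $h\to0$ and recall \eqref{eq:khintchine}. We have found trace preserving automorphisms of $A*\Cstar(s)$ which move $F$ arbitrarily little and bring $s$ arbitrarily close to $A$.

\emph{Conclusion.} These automorphisms extend to $\Phi(A)$ by fixing $s_2,s_3,\dotsc$. Apply the construction successively to $s_1,\dotsc,s_k$, each time adding to $F$ the approximants in $A$ found before. The composition almost fixes $F$ and brings each of $s_1,\dotsc,s_k$ close to $A$. It therefore brings any prescribed polynomial in $F$ and $s_1,\dotsc,s_k$ close to $A$, and Proposition \ref{prop:intertwining} finishes the proof.
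\end{proof}

\begin{corollary}\label{cor:nuclear}
Let each of $A$ and $B$ be a free product of at least two and at most countably many tracial \Cstar-algebras different from $\CC$, all nuclear and satisfying the UCT. If $A$ and $B$ are simple, then they are isomorphic if and only if their Elliott invariants are.
\end{corollary}
\begin{proof}
The algebra $\CC^2*\CC^2$ is never simple, so $A\cong\Phi(A)$ and $B\cong\Phi(B)$ by Theorem \ref{thm:absorption}. Now \cite[Theorem A]{ELN} says that for such free products $A*D\cong B*D$ if and only if the Elliott invariants of these two algebras agree. Here $D$ is the infinite free power of $\mathrm C([0,1])$ with Lebesgue measure, which is isomorphic to $\cS_\infty$.
\end{proof}

\begin{example}
Let $G=G_1*_HG_2$, where $H$ is finite, $[G_1:H]\geq2$ and $[G_2:H]\geq3$, and the $G_\iota$ are arbitrary countable groups. At the projection of the trivial representation of $H$, the number of loops of length $2k$ is the number of $H$-double cosets of reduced words of that length beginning in $G_1$. This is at least $2^k/|H|$, so the amalgam is non-elementary. Hence if $G$ is \Cstar-simple, then $\Cstar_r(G)\cong\Cstar_r(G)*\cS_\infty$, and consequently $L(G)\cong L(G*\mathbb F_\infty)$.
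\end{example}

\section{Classifying amalgams of finite dimensional algebras}
\label{sec:classification}

In this section we regard an amalgam of finite dimensional algebras as a presentation of its $\rK_0$-group, and show that Tietze transformations do not change the algebra once $\cS_\infty$ is adjoined. The constructions are tracial analogues of Bergman's universal ring constructions \cite{Bergman}. Corner computations of the kind used here go back to Voiculescu and Dykema \cite{VDN,Dykema93}, and \Cstar-algebraic versions appear in \cite{HaP,ELN}.

It is convenient to allow traces which are not normalised. Matrix algebras carry the trace $\tau\ot\mathrm{Tr}$, corners carry the restricted trace, and the trace of $\Phi(A)$ is scaled so as to extend that of $A$. We write $A\sim B$ if $B\cong p\rM_n(A)p$ for a full projection $p$, and $A\approx B$ if $\Phi(A)\sim\Phi(B)$. Either equivalence induces an isomorphism $\rK_0(A)\cong\rK_0(B)$, of which we keep track. An equivalence between two algebras constructed from $A$ is always meant to commute with the natural maps from $\rK_0(A)$.

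\begin{lemma}\label{lem:swindle}
Let $A$ be a tracial \Cstar-algebra.
\begin{enumerate}
\item\label{it:adjoin} Let $A'\subset\Phi(A)$ be generated by $A$ and elements $p_js_jp_j'$, $j\geq 1$, where for each $j$ the projections $p_j,p_j'\in A$ are equal or orthogonal. Then there is an isomorphism $\Phi(A')\cong\Phi(A)$ fixing $A$.
\item\label{it:corner} If $p\in\rM_n(A)$ is a full projection, then there is an isomorphism $\Phi(p\rM_n(A)p)\cong p\rM_n(\Phi(A))p$ fixing $p\rM_n(A)p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cR$ be the real \Cstar-algebra of real elements of $A^e$. Given projections $P_j\in\cR$, consider the left Hilbert module $E=\bigoplus_j\cR P_j$. By \eqref{eq:khintchine}, the algebra $\Cstar(A,P_j\sh s_j:j\geq1)$ contains the elements $s(\mu)=\sum_j\mu_j\sh s_j$ for $\mu\in E$. Their covariances $\rE_A(s(\mu)as(\nu))=\vphi((1\ot a)\sum_j\mu_j\nu_j^*)$ only involve the inner product of $E$. So, up to an isomorphism fixing $A$, this algebra depends only on the isomorphism class of $E$. As $E$ is a direct summand of $\cR^\infty$, the Eilenberg swindle gives $E\oplus\cR^\infty\cong\cR^\infty$. Hence $E\cong\cR^\infty$ as soon as $E$ has $\cR^\infty$ as a direct summand.

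For \ref{it:adjoin}, use the projections $p_j\ot p_j$ or $p_j\ot p_j'+p_j'\ot p_j$, together with infinitely many copies of $1$. For \ref{it:corner}, first let $n=1$ and take all $P_j$ equal to $P=p\ot p$. This projection is full in $A^e$ and hence in $\cR$, so $\cR$ is a direct summand of some $(\cR P)^k$. Thus $\Phi(A)\cong\Cstar(A,ps_jp:j\geq1)$, and by \ref{S2} the corner of the latter algebra at $p$ is $\Phi(pAp)$. The general case follows by applying this to $p$ and to $e_{11}$ in $\rM_n(A)$.
\end{proof}

In particular $A\sim B$ implies $A\approx B$, and we have $A\approx\Phi(A)$ and $A\oplus A'\approx\Phi(A)\oplus A'$. So $\approx$ is compatible with direct sums.

\begin{notation}\label{not:gluing}
Let $p,p'\in A$ be non-zero orthogonal projections of the same trace. Let $C=\Cstar(1,p,p')$, and let $\tilde C\supset C$ be the copy of $\rM_2(\CC)$ or $\rM_2(\CC)\oplus\CC$ obtained by adjoining a matrix unit $v$ with $v^*v=p$ and $vv^*=p'$. We say that
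\[
A[p,p']=A*_C\tilde C
\]
arises by \emph{gluing} $p$ to $p'$. This is a reduced HNN extension in the sense of Ueda \cite{Ueda}. Its trace is characterised by vanishing on the words $a_0v_1a_1\dotsm v_ka_k$ with $k\geq1$, $a_i\in A$ and $v_i\in\{v,v^*\}$, in which $\tau(pa_i)=0$ for each subword $va_iv^*$ and $\tau(p'a_i)=0$ for each subword $v^*a_iv$.
\end{notation}

This characterisation shows that $fA[p,p']f=(fAf)[p,p']$ for projections $f\geq p+p'$ in $A$. Thus we can glue any two non-zero projections over $A$ of the same trace, after moving them to orthogonal positions in a matrix algebra. Up to $\sim$, the result only depends on their Murray--von Neumann classes, and gluing is compatible with $\sim$. By \eqref{eq:assoc} we have $B[p,p']=B*_AA[p,p']$ whenever $A\subset B$. So gluings commute with each other and with $\Phi$. In view of Section \ref{sec:k-theory}, any $x,x'\in\rK_0(A)$ with $\tau_*(x)=\tau_*(x')>0$ therefore give an algebra $A[x,x']$, obtained by gluing projections over $\Phi(A)$. It is well defined up to $\approx$, and the construction is compatible with $\approx$.

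Gluings also describe amalgams. For finite dimensional $C$, the algebra $\rM_2(C)$ arises from $C\oplus C$ by gluing the two copies of a minimal projection in each simple summand. Further,
\begin{equation}\label{eq:matrix}
\rM_2(A_1*_CA_2)\cong(A_1\oplus A_2)*_{C\oplus C}\rM_2(C),
\end{equation}
as one checks on reduced words. Likewise, a reduced HNN extension of $A_1$ over $C$ is a full corner of $\rM_2(A_1)*_{C\oplus C}\rM_2(C)$ \cite{Ueda}. By \eqref{eq:assoc}, both constructions are thus, up to $\sim$, finite sequences of gluings of projections from the two copies of $C$.

\begin{lemma}\label{lem:tietze}
Let $A$ be a tracial \Cstar-algebra and let $\CC f$ and $\CC f'$ be one dimensional algebras with traces $\tau(f),\tau(f')>0$.
\begin{enumerate}
\item\label{it:one} If $x\in\rK_0(A)$ has trace $\tau(f)$, then $(A\oplus\CC f)[[f],x]\approx A$, with $[f]\mapsto x$.
\item\label{it:two} If $y\in\rK_0(A)$ has trace $\tau(f+f')$, then $(A\oplus\CC f\oplus\CC f')[[f+f'],y]\approx A\oplus\CC f$, with $[f]\mapsto[f]$ and $[f']\mapsto y-[f]$.
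\item\label{it:difference} Up to $\approx$, the algebra $A[x,x']$ only depends on $x-x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In \ref{it:one} and \ref{it:two} we may replace $A$ by a corner of a matrix algebra over $\Phi(A)$, and so assume that $x$, respectively $y$, is the class of $1_A$. Then the gluing in \ref{it:one} is $\rM_2(A)$.

By \eqref{eq:matrix}, the gluing in \ref{it:two} is $\rM_2(A*(\CC f\oplus\CC f'))$. On the other hand, Lemma \ref{lem:swindle} gives $A\oplus\CC f\approx\Cstar(A\oplus\CC f,c)$ with $c=1_Asf$. By \ref{S3}, the polar part of $c$ belongs to this algebra and makes $f$ equivalent to the support projection of $cc^*$. So $1_A$ is full, and its corner is
\[
A*\Cstar(1_A,cc^*)\cong A*(\Cstar(fsf)\oplus\CC f').
\]
This algebra arises from $A*(\CC f\oplus\CC f')$ by adjoining $fsf$, so Lemma \ref{lem:swindle} proves \ref{it:two}.

For \ref{it:difference} it suffices to show $A[x+z,x'+z]\approx A[x,x']$ when $\tau_*(z)>0$. Let $\tau(f)=\tau_*(z)$ and $\tau(f')=\tau_*(x)$, and apply to $A\oplus\CC f\oplus\CC f'$ the three gluings
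\[
([f],z),\qquad([f'],x),\qquad([f+f'],x'+z).
\]
If they are performed in this order, the result is $A[x+z,x'+z]$ by \ref{it:one}. If instead we perform the third and then the first one, we obtain $A$ with $[f']\mapsto x'$, by \ref{it:two} and \ref{it:one}. The second gluing then produces $A[x,x']$.
\end{proof}

For $g\in\rK_0(A)$ with $\tau_*(g)=0$ we may now write $A[g]=A[x,x']$, where $g=x-x'$. The iterated gluing $A[g_1,\dotsc,g_l]$ does not change under permutations and sign changes of the $g_i$. Nor does it change when $g_2$ is replaced by $g_2+g_1$, since $g_1$ vanishes in $\rK_0(A[g_1])$. Hence
\begin{equation}\label{eq:GL}
A[g_1,\dotsc,g_l]\text{ is invariant under the action of }\mathrm{GL}_l(\ZZ)\text{ on }(g_1,\dotsc,g_l).
\end{equation}

Let $\cF$ be the class of tracial \Cstar-algebras $A$ such that $A\sim A_1*_CA_2$ with $A_1$ and $A_2$ finite dimensional. By \eqref{eq:matrix}, every $A\in\cF$ satisfies
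\begin{equation}\label{eq:presentation}
A\sim F[p_1,p_1']\dotsm[p_l,p_l']
\end{equation}
for a finite dimensional algebra $F$, which we may take to be commutative, and projections $p_i,p_i'$ over $F$. Conversely, every algebra of this form lies in $\cF$. Indeed, after making all the projections orthogonal in some large $\rM_n(F)$, the gluing is the amalgam of $\rM_n(F)$ and $\rM_2(\CC)^{l}\oplus\CC$ over $\CC^{2l+1}$. With $g_i=[p_i]-[p_i']$, the sequence \eqref{eq:FG} for this amalgam reduces to
\begin{equation}\label{eq:K-presentation}
0\to\rK_1(A)\to\ZZ^l\xrightarrow{(g_1,\dotsc,g_l)}\rK_0(F)\to\rK_0(A)\to0 .
\end{equation}

\begin{proposition}\label{prop:stable}
Let $A,B\in\cF$. Assume that $\rK_1(A)\cong\rK_1(B)$, and that there is an isomorphism $\chi\colon\rK_0(B)\to\rK_0(A)$ preserving the trace and the class of the unit. Then $\Phi(A)\cong\Phi(B)$.
\end{proposition}
\begin{proof}
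As above, write $A\approx F[g_1,\dotsc,g_l]$ and $B\approx F'[g_1',\dotsc,g'_{l'}]$ with $F=\CC^k$ and $F'=\CC^{k'}$. Let $\mathcal N$ be the kernel of the map $\rK_0(F)\oplus\rK_0(F')\to\rK_0(A)$ given by the natural maps and $\chi$. For each minimal projection $f_j'\in F'$ choose $x_j\in\rK_0(F)$ with $[f_j']-x_j\in\mathcal N$. Then $\tau_*(x_j)=\tau(f_j')$, and Lemma \ref{lem:tietze}\,\ref{it:one} gives
\[
A\approx(F\oplus F')\big[g_1,\dotsc,g_l,[f_1']-x_1,\dotsc,[f'_{k'}]-x_{k'}\big].
\]
These $l+k'$ elements generate $\mathcal N$. By symmetry, $B$ is obtained from $F\oplus F'$ by gluing along $l'+k$ generators of $\mathcal N$. By \eqref{eq:K-presentation}, both $k-l$ and $k'-l'$ equal $\operatorname{rk}\rK_0(A)-\operatorname{rk}\rK_1(A)$, so the two tuples have the same length $m$. Since $\mathcal N$ is free abelian, any two surjections $\ZZ^m\to\mathcal N$ differ by an element of $\mathrm{GL}_m(\ZZ)$. So \eqref{eq:GL} provides an equivalence $B\approx A$, and it induces $\chi$. That is, $\Phi(B)\cong p\rM_n(\Phi(A))p$ with $[p]=\chi([1_B])=[1_A]$. By cancellation in $\Phi(A)$, the projection $p$ is equivalent to $1_A$.
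\end{proof}

To remove $\Phi$, we transport Theorem \ref{thm:absorption} along Morita equivalences.

\begin{lemma}\label{lem:morita-absorption}
If $B\sim A$, where $A$ is a simple non-elementary amalgam over a finite dimensional algebra, then $B\cong\Phi(B)$.
\end{lemma}
\begin{proof}
Write $B=p\rM_n(A)p$. By Theorem \ref{thm:absorption} there is an isomorphism $\alpha\colon A\to\Phi(A)$ whose amplification satisfies $\|\alpha(p)-p\|<1$. Then $B\cong p\rM_n(\Phi(A))p\cong\Phi(B)$, by Lemma \ref{lem:swindle}.
\end{proof}

\begin{theorem}\label{thm:classification}
Let $A,B\in\cF$ be simple and infinite dimensional. Then $A\cong\Phi(A)$, and $A\cong B$ if and only if $\Ell(A)\cong\Ell(B)$.
\end{theorem}
\begin{proof}
Normalise both traces. Lemmas \ref{lem:non-elementary} and \ref{lem:morita-absorption} give $A\cong\Phi(A)$ and $B\cong\Phi(B)$. In particular both algebras have a unique tracial state. So an isomorphism of their invariants provides the hypotheses of Proposition \ref{prop:stable}.
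\end{proof}

\section{The isomorphism problem for Hecke \texorpdfstring{\Cstar}{C*}-algebras}
\label{sec:hecke}

In this section we apply the classification to groups and Hecke algebras. We first treat the simple case and then turn to small parameters for $(\ZZ/2\ZZ)^{*n}$.

\begin{corollary}\label{cor:virtually-free}
Theorem \ref{thm:classification} applies to $\Cstar_r(G)$ for every non-trivial, finitely generated, virtually free icc group $G$, and to every simple Hecke \Cstar-algebra $\Cstar_{\mathbf q}(W)$ of a virtually free right-angled Coxeter group.
\end{corollary}
\begin{proof}
The algebra $\Cstar_r(G)$ is simple, since $G$ is icc and has a non-abelian free subgroup of finite index \cite{dlH}. Moreover $G$ is the fundamental group of a finite graph of finite groups \cite{KPS}. By the discussion around \eqref{eq:matrix}, the algebra $\Cstar_r(G)$ is of the form \eqref{eq:presentation}, with $F$ the direct sum of the group algebras of the vertex groups.

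If $W$ is virtually free, then $\Gamma$ has no induced cycle of length at least four, since such a cycle yields a closed surface subgroup. So every non-empty induced subgraph has a vertex whose link is a clique \cite{Dirac}. Removing such vertices one at a time, the decomposition recalled in Section \ref{sec:k-theory} exhibits $\Cstar_{\mathbf q}(W)$ as an iterated amalgam of clique algebras. Each amalgamated subalgebra is contained in one of the clique algebras of the smaller graph. So $\Cstar_{\mathbf q}(W)$ is of the form \eqref{eq:presentation}. It is finite dimensional only if $\Gamma$ is complete, and then it is not simple.
\end{proof}

The parameters for which $\Cstar_{\mathbf q}(W)$ is simple were determined by Klisse \cite{Klisse}. So Corollary \ref{cor:virtually-free} can be combined with the formulas of Section \ref{sec:k-theory} to give concrete statements.

\begin{example}\label{ex:cliques}
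Let $W$ be a right-angled Coxeter group whose commutation graph has $m$ cliques, the largest of which has size $c$. Subtracting multiples of the class of a largest clique from the classes of the other non-empty cliques, we obtain a basis of $\rK_0(\Cstar_r(W))\cong\ZZ^m$ which begins with the unit and has traces $(1,2^{-c},0,\dotsc,0)$. Hence the pair $(m,c)$ is a complete invariant for the reduced \Cstar-algebras of virtually free icc right-angled Coxeter groups. The groups
\[
\big((\ZZ/2\ZZ*\ZZ/2\ZZ)\times\ZZ/2\ZZ\big)*\ZZ/2\ZZ\qquad\text{and}\qquad(\ZZ/2\ZZ)^2*(\ZZ/2\ZZ)^2
\]
of \cite[Examples 4.4 and 4.8]{RS} both have $(m,c)=(7,2)$, so their reduced \Cstar-algebras are isomorphic. Similarly, \eqref{eq:FG} and Theorem \ref{thm:classification} give
\[
\Cstar_r(\mathrm{PSL}_2(\ZZ)*\mathrm{PSL}_2(\ZZ))\cong\Cstar_r(\ZZ/2\ZZ*\ZZ/6\ZZ).
\]
On both sides $\rK_1$ vanishes, and $\rK_0\cong\ZZ^7$ has a basis which begins with the unit and has traces $(1,\frac16,0,\dotsc,0)$.
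\end{example}

Now let $n\geq3$. The algebra $\Cstar_q((\ZZ/2\ZZ)^{*n})$ is generated by the unit and $n$ free projections $e_1,\dotsc,e_n$ of trace $t=\frac q{1+q}$. By Dykema's work \cite{Dykema99}, see \cite[Example 5.1]{RS}, it is simple exactly when $q>\frac1{n-1}$. For $q<\frac1{n-1}$, that is for $nt<1$, it is the direct sum of $\CC$ and a simple algebra with unit $\bigvee_ie_i$.

\begin{proposition}\label{prop:small}
If $q<\frac1{n-1}$, then $\Cstar_q((\ZZ/2\ZZ)^{*n})$ is isomorphic as a \Cstar-algebra to $\CC\oplus(\CC^n*\cS_\infty)$, where $\CC^n$ carries the uniform trace.
\end{proposition}
\begin{proof}
Denote the Hecke algebra by $A=\CC\oplus A'$. We first show that $A'\cong\Phi(A')$. Since $t<\frac12$, we have $\|e_1e_2\|^2=4t(1-t)<1$. So $e=e_1\vee e_2$ belongs to $Q=\Cstar(1,e_1,e_2)$, and $Q=eQ\oplus\CC(1-e)$. Dykema's description of such corners \cite[Proposition 2.8]{Dykema99} gives
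\[
eAe=eQ*e\Cstar(1,e,e_3,\dotsc,e_n)e .
\]
The first factor is infinite dimensional, and the second contains the non-scalar element $ee_3e$. So this free product is non-elementary. It is a corner of the simple algebra $A'$, and Lemma \ref{lem:morita-absorption} applies.

Next let $\tilde A=\CC\oplus\tilde A'$ be generated by $A$ and the elements $e_is_ie_i$. Then $\Phi(\tilde A')\cong\Phi(A')$ by Lemma \ref{lem:swindle}, and $\tilde A$ is the free product of the $n$ algebras $\Cstar(e_is_ie_i)\oplus\CC(1-e_i)$. We give a second model of $\tilde A$. Let $F=\CC f_0\oplus\dotsb\oplus\CC f_n$, with $\tau(f_0)=1$ and $\tau(f_i)=t$ for $i\geq1$. Put $f=1-f_0$ and $c_i=f_0s_if_i$, and let $E=\Cstar(F,c_1,\dotsc,c_n)$. By \ref{S3} the elements $c_ic_i^*$ are free in $f_0Ef_0$, which they generate together with $f_0$. Hence $f_0Ef_0\cong\tilde A$, with the support projection of $c_ic_i^*$ corresponding to $e_i$.

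The element $c=\sum_ic_i$ has the same covariances over $F$ as $f_0sf$, and $\tau(f)=nt<\tau(f_0)$. So \ref{S3} shows that $c^*c$ is invertible in $fEf$, and that
\[
fEf=fF*\Cstar(c^*c)\cong\CC^n*\Cstar(s).
\]
The polar part of $c$ lies in $E$ and makes $f$ equivalent to the support projection of $\sum_ic_ic_i^*$, which corresponds to $\bigvee_ie_i$. Thus $\tilde A'\cong\CC^n*\Cstar(s)$, and $A'\cong\Phi(\tilde A')\cong\CC^n*\cS_\infty$.
\end{proof}

\begin{theorem}\label{thm:hecke}
Let $n\geq3$ and $q_1,q_2\in(0,1]$. The \Cstar-algebras $\Cstar_{q_1}((\ZZ/2\ZZ)^{*n})$ and $\Cstar_{q_2}((\ZZ/2\ZZ)^{*n})$ are isomorphic if and only if one of the following conditions holds.
\begin{itemize}
\item $q_1=q_2$.
\item $q_1,q_2<\frac1{n-1}$.
\item $q_1,q_2>\frac1{n-1}$ are rational, and $\frac1{1+q_1}$ and $\frac1{1+q_2}$ have the same order in $\QQ/\ZZ$.
\end{itemize}
\end{theorem}
\begin{proof}
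Raum and Skalski proved that one of these conditions is necessary, and that under the third one the unordered Elliott invariants agree \cite[Theorem B]{RS}. In that case both algebras are simple, so they are isomorphic by Corollary \ref{cor:virtually-free}. The second condition is sufficient by Proposition \ref{prop:small}.
\end{proof}

For example, $\Cstar_{5/6}((\ZZ/2\ZZ)^{*3})\cong\Cstar_{4/7}((\ZZ/2\ZZ)^{*3})$, since the two values of $\frac1{1+q}$ are $\frac6{11}$ and $\frac7{11}$.

\begin{remark}
Some restriction on the Coxeter type is needed in Corollary \ref{cor:virtually-free}. The complete bipartite graph $K_{3,3}$ and the path on eight vertices both have $(m,c)=(16,2)$ in the notation of Example \ref{ex:cliques}. The reduced \Cstar-algebras of their Coxeter groups are simple, have a unique trace, and have the same unordered Elliott invariant. They are not isomorphic: the first group is a product of two non-amenable groups, whereas the von Neumann algebra of the second one is solid \cite{Ozawa}. We do not know whether the classification extends to the Hecke \Cstar-algebras of right-angled hyperbolic polygons.
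\end{remark}

\end{document}
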